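\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\fc}{\mathfrak c}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\ind}{\mathbf 1}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[Critical fluctuations for a reaction-diffusion model]{Critical fluctuations for a reaction-diffusion model: the dynamical $\Phi^4_d$ equation in dimensions $d\le 3$}
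\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study simple exclusion combined with finite-range spin flips on the discrete torus, at the point where the reaction term becomes bistable. In each dimension $d=1,2,3$ we prove that the fluctuation field converges to the solution of the dynamical $\Phi^4_d$ equation. The result covers the model of De Masi, Ferrari and Lebowitz, and renormalization amounts to a vanishing shift of its critical parameter. The proof compares the correlation functions of the particle system with those of a regularized equation on short time intervals, and then replaces one dynamics by the other, interval by interval. It needs no knowledge of the invariant measure and no discrete version of regularity structures.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this article we derive a nonlinear singular stochastic PDE from a non-reversible particle system with short-range interactions. The system is the superposition of exclusion and Glauber dynamics introduced in \cite{DFL}. Its hydrodynamic equation is a reaction-diffusion equation, and its fluctuations in the hydrodynamic scale are Gaussian. Jara and Menezes obtained these fluctuations from a sharp relative entropy estimate \cite{JM1}. Their method has since given Gaussian limits for several other systems in dimension $d\le3$ \cite{JM2,JL,LS}.

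When the linear part of the reaction term vanishes, the fluctuations grow until the cubic term stops them, and the expected limit is the dynamical $\Phi^4_d$ equation. Such a limit is known for Ising models with Kac interactions in dimensions one \cite{BPRS}, two \cite{MW} and three \cite{GMW}. There the range of the interaction diverges, and the microscopic equation for the field is almost closed. For the reaction-diffusion model, Dagallier and Landim \cite{DL} and Cardoso, Landim and Tsunoda \cite{CLT} treat dimension one with a weak reaction. In their regime only the total magnetization is slow, and its limit is a one-dimensional diffusion. The derivation of $\Phi^4_d$ for $d\le3$ is singled out in \cite{CLT} as one of the central challenges in the area. Theorem \ref{main} gives this derivation for the dynamics.

The difficulty is that the drift is a product of neighbouring spins, which has to be replaced by a function of the field and renormalized at the same time. We do both at the level of correlation functions, whose evolution is linear. We expand this evolution in powers of the reaction. In a suitable weighted norm, a change of scale can amplify only one number beyond its natural size, and we adjust that number through the flip rate. Every term of the expansion is then close to the corresponding term for a regularized $\Phi^4_d$ equation (Theorem \ref{renorm}). An induction over scales shows that the expansion describes the true process up to times that are a small negative power of the system size (Proposition \ref{apriori}). To reach macroscopic times we use only the stability of the limiting equation, which we take from \cite{JP} and, for $d\le2$, from \cite{DD}.

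Several ideas are borrowed. Restarting short-time estimates on correlation functions is the scheme of De Masi and Presutti \cite{DP}. Bounding high orders by low orders through the semigroup property follows Lyons' extension theorem \cite{Ly}. Fixing the relevant parameter at the largest scale is standard in the renormalization group, see \cite{Ku,Du} for stochastic PDEs. The last step is Lindeberg's replacement method, with a smooth maximum as in \cite{Ch}.

\section{Notation and Results}

\subsection{The reaction-diffusion process at the critical point}

Fix $d\in\{1,2,3\}$. Let $\TT=(\RR/\ZZ)^d$ and $\TT_n=(\ZZ/n\ZZ)^d$. We use spins $\sigma\in\{-1,1\}^{\TT_n}$ instead of occupation variables. Consider the rate
\begin{equation}\label{rate}
c(\sigma)=\sum_{y}\beta_y(1-\sigma_0\sigma_y)+\sum_{\{y,z\}}\lambda_{y,z}\,\sigma_y\sigma_z .
\end{equation}
The sums are finite, and run over points and pairs of distinct points of $\ZZ^d\setminus\{0\}$. We assume
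\begin{equation}\label{assume}
c>0,\qquad \beta_y=\beta_{-y}\ge0,\qquad \lambda_{y,z}=\lambda_{-y,-z},\qquad g:=2\sum\lambda_{y,z}>0,
\end{equation}
and put $\chi:=4\sum\beta_y>0$. Under the product measure with magnetization $m$, the mean of $-2\sigma_0c(\sigma)$ is $-gm^3$. Thus the reaction term is critical. Given $\fc\in\RR$, the \emph{reaction-diffusion process} has generator
\begin{equation}\label{gen}
L_nf(\sigma)=n^2\sum_{x\in\TT_n}\sum_{j=1}^d[f(\sigma^{x,x+e_j})-f(\sigma)]
+\sum_{x\in\TT_n}\Big(n^{d/2}c(\tau_x\sigma)-\frac{\fc}{2}\Big)[f(\sigma^x)-f(\sigma)].
\end{equation}
Here $\sigma^{x,y}$ is obtained by exchanging two spins, $\sigma^x$ by flipping one, and $\tau_x$ is the translation. We will have $\fc=o(n^{d/2})$, so the rates are positive for large $n$.

Divide $\TT$ into cubes of side $1/n$ centered at the points of $n^{-1}\TT_n$, and let $[x]$ be the site whose cube contains $x$. The fluctuation field is
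\[
\Phi^n_t(x):=n^{d/4}\sigma_{[x]}(t),\qquad x\in\TT .
\]

\subsection{The limiting equation and the fluctuation theorem}

Let $\xi$ be space-time white noise. Let $\varrho$ be a smooth, even, compactly supported probability density, and $\varrho_n=n^d\varrho(n\,\cdot)$. For $\mu\in\RR$ consider
\begin{equation}\label{spde}
\partial_t\tilde\Phi=\Delta\tilde\Phi-g\tilde\Phi^3+\tilde\fc\,\tilde\Phi+\sqrt\chi\,\varrho_n*\xi,
\qquad \tilde\fc=\mu+3g\chi\,\mathfrak a_n-3g^2\chi^2\,\mathfrak b_n .
\end{equation}
For $d\ge2$, $\mathfrak a_n$ is the variance of the stationary solution of $(\partial_t-\Delta+1)Z=\varrho_n*\xi$. For $d=3$, $\mathfrak b_n=O(\log n)$ is the second renormalization constant of \cite{JP}. In the remaining cases these constants are zero. As $n\to\infty$ the solution of \eqref{spde} converges \cite{DD,Ha,JP}. Its limit is, by definition, the solution of the \emph{dynamical $\Phi^4_d$ equation} with parameters $(g,\chi,\mu)$.

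\begin{theorem}[Critical fluctuations]\label{main}
Let $d\le3$ and assume \eqref{assume}. There are constants $\fc^*_n$, with $\fc_n^*=0$ if $d=1$ and $|\fc^*_n|\le n^{d-2+o(1)}$ if $d=2,3$, such that the following holds.

Fix $\mu\in\RR$, $T>0$ and a continuous $\varphi:\TT\to\RR$. Take $\fc=\fc^*_n+\mu$ in \eqref{gen}, and start from the product measure $\pi_n$ with means $n^{-d/4}\varphi(x/n)$. Then $\Phi^n$ converges in law, in $D([0,T];H^{-1}(\TT))$, to the solution of the dynamical $\Phi^4_d$ equation with parameters $(g,\chi,\mu)$ and initial condition $\varphi$.

The same holds if the coefficients in \eqref{rate} depend on $n$, have a fixed finite support, satisfy \eqref{assume}, and converge to coefficients that satisfy \eqref{assume}.
\end{theorem}

The last assertion holds because all our estimates are locally uniform in the coefficients. It gives the result for the classical rates
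\[
c^\upsilon(\sigma)=\frac1d\sum_{j=1}^d(1-\upsilon\sigma_0\sigma_{e_j})(1-\upsilon\sigma_0\sigma_{-e_j}),
\]
which for $d=1$ are those of \cite{DFL,DL,CLT}.

\begin{corollary}
For every $\mu$ there is a sequence $\upsilon_n=\frac12+O(n^{-1/2+o(1)})$ such that the process with flip rates $n^{d/2}c^{\upsilon_n}(\tau_x\sigma)$ converges as above, with parameters $(\frac12,4,\mu)$.
\end{corollary}

\begin{proof}
The rate $c^\upsilon-(1-2\upsilon)$ has the form \eqref{rate}, with $g=2\upsilon^2$ and $\chi=8\upsilon$. The constant $\fc_n^*(\upsilon)$ defined by \eqref{tuning} is continuous in $\upsilon$. Solve $2n^{d/2}(2\upsilon-1)=\fc^*_n(\upsilon)+\mu$ by the intermediate value theorem.
\end{proof}

\begin{remark}
After a change of units, \eqref{gen} is the model of \cite{DFL} in its usual scaling, on a torus of side $n^{d/4}$ and at times of order $n^{d/2}$. The exchanges are faster than the flips exactly when $d<4$. We do not treat flip rates of degree higher than two, nor the stationary state.
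\end{remark}

\subsection{Structure of the fluctuations proof}

We call \eqref{gen} the \emph{lattice model} and \eqref{spde} the \emph{continuum model}. Statements without a tilde apply to both, unless the two are being compared.

\medskip\noindent\textbf{Step 1: The hierarchy.}
In Section \ref{s3} we write the equations for the correlation functions and define the terms $T_k(t)$ of their expansion.

\medskip\noindent\textbf{Step 2: Renormalization.}
In Section \ref{s4} we choose $\fc^*_n$. We prove that $T_k(t)$ is bounded by the $k$-th power of a small parameter, and that it is asymptotically the same for both models.

\medskip\noindent\textbf{Step 3: Closing the hierarchy.}
In Section \ref{s5} we define good states. We bound the true correlation functions started from a good state, and this controls the remainder of the expansion.

\medskip\noindent\textbf{Step 4: Putting the proof together.}
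In Section \ref{s6} we replace the lattice model by the continuum model in short time steps. Each replacement costs much less than the length of the step. This proves tightness and identifies the limit.

\section{Correlation functions}\label{s3}

\subsection{Definitions}

Put
\[
\varepsilon=\frac1n,\quad \Lambda=\log^2n,\quad \bar t=t\vee\varepsilon^2,\quad r_t=\Lambda\,\bar t^{\,1/2},\quad
\alpha=\frac d5,\quad \gamma=1-\frac{3\alpha}2,\quad \zeta=1-\frac d4 .
\]
Note that $\gamma\ge\frac1{10}$. We write $A\lesssim B$ if $A\le C\Lambda^CB$. We write $A\prec B$, or $A=O_\prec(B)$, if $\norm A_{L^p(\PP)}\le C_{p,\epsilon}n^\epsilon B$ for all $p\ge1$ and $\epsilon>0$. A quantity is \emph{negligible} if it is $O(n^{-D})$ for every $D$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. Constants may depend on the number of points and on the order of an expansion. They never depend on $n$, positions, times or length scales.

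Both fields satisfy $\norm{\Phi_t}_\infty\prec n^C$. For the continuum model with $\norm{\Phi_0}_\infty\le n$ this follows from the maximum principle. Hence events of negligible probability can be discarded in expectations. The random fields we estimate are constant on cubes or have polynomially bounded H\"older norms. Pointwise bounds $\prec$ are therefore also bounds on the supremum.

A \emph{configuration} is an unordered tuple $\bx=\{x_1,\dots,x_j\}$ of points of $\TT$, of size $|\bx|=j$. It is \emph{admissible} if its points lie in distinct cubes. Let $\Phi_\bx=\prod_i\Phi(x_i)$, except that in the lattice model $\Phi_\bx=0$ when $\bx$ is not admissible. The correlation functions $S_t(\bx)=\EE\,\Phi_\bx(t)$ solve
\begin{equation}\label{hier}
\partial_tS=(\cL_0+\cV+\fc\,\cN)S,\qquad \cN f(\bx)=|\bx|f(\bx),\qquad \cV=\cV^++\cV^0+\cV^- .
\end{equation}
For the continuum model, It\^o's formula gives $\tilde\cL_0=\sum_i\Delta_{x_i}$, $\tilde\cV^0=0$ and
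\[
\tilde\cV^+f(\bx)=-g\sum_if(\bx\cup\{x_i,x_i\}),\qquad
\tilde\cV^-f(\bx)=\chi\sum_{i<k}\varrho_n^{*2}(x_i-x_k)f(\bx\setminus\{x_i,x_k\}).
\]
For the lattice model, identify an admissible configuration with a set $A\subset\TT_n$. A flip at $x\in A$ changes the sign of $\prod_{y\in A}\sigma_y$. Using $\sigma_y^2=1$, one finds that $\cL_0$ generates the symmetric exclusion process with jump rates $n^2\ind_{|y|=1}+2n^{d/2}\beta_y$. With the shorthand $B=\{x+y,x+z\}$, the other terms are
\begin{align*}
\cV^+f(A)&=-2\sum_{x\in A}\sum_{\{y,z\}}\lambda_{y,z}\ind_{A\cap B=\emptyset}\,f(A\cup B),\\
\cV^0f(A)&=-2n^{d/2}\sum_{x\in A}\Big[\sum_y\beta_y\ind_{x+y\in A}\,f(A)+\sum_{\{y,z\}}\lambda_{y,z}\ind_{|A\cap B|=1}\,f(A\triangle B)\Big],\\
\cV^-f(A)&=2n^d\sum_{x\in A}\Big[\sum_y\beta_y\ind_{x+y\in A}\,f(A\setminus\{x,x+y\})-\sum_{\{y,z\}}\lambda_{y,z}\ind_{B\subset A}\,f(A\setminus B)\Big].
\end{align*}
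A lattice operator acts on an arbitrary function by first averaging it over cubes, and returns zero at configurations that are not admissible. In this way all operators are signed kernels $E(\bx,d\by)$ on the same space.

Let $k_*=\lfloor1/\zeta\rfloor$, which equals $1,2,4$ for $d=1,2,3$. We split $\fc=\fc_1+\dots+\fc_{k_*}$ and set $\fc_k=0$ for $k>k_*$. In the continuum model, $\mu$ is assigned to $\tilde\fc_{k_*}$, the term with $\mathfrak a_n$ to $\tilde\fc_2$, and the term with $\mathfrak b_n$ to $\tilde\fc_4$. The lattice constants are chosen in \eqref{tuning}. Let $\cV_1=\cV+\fc_1\cN$ and $\cV_k=\fc_k\cN$ for $k\ge2$, and define
\begin{equation}\label{dyson}
T_0(t)=e^{t\cL_0},\qquad T_k(t)=\sum_{l=1}^k\int_0^tT_{k-l}(t-s)\cV_lT_0(s)\,ds,\qquad T^{\le K}=\sum_{k\le K}T_k .
\end{equation}
These are the Taylor coefficients in $z$ of $\exp t(\cL_0+\sum_lz^l\cV_l)$. Hence
\begin{equation}\label{chen}
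T_k(s+t)=\sum_{l=0}^kT_l(s)T_{k-l}(t).
\end{equation}

Let $d_i(\bx)=\varepsilon\vee\min_{k\ne i}|x_i-x_k|$, with $d_1=1$ if $|\bx|=1$. For $\varepsilon\le R\le1$ define
\[
v_R(\bx)=\prod_i\Big(1\vee\frac R{d_i(\bx)}\Big)^\alpha,\qquad w_R(\bx)=R^{-d|\bx|/4}v_R(\bx),
\]
\[
\norm E_{R,j}=\sup_{|\bx|=j}\frac1{w_R(\bx)}\int|E|(\bx,d\by)\,w_R(\by).
\]
A bound on $\norm E_R$ means a bound on $\norm E_{R,j}$ for each fixed $j$. Our kernels change the size by a bounded amount, so such bounds multiply under composition.

\subsection{Inequalities}

In this subsection $t\le C$. Let $A_t$ be the kernel that moves each point, independently, to a uniform position within distance $r_t$. Let $v_{R,t}\le v_R$ be defined like $v_R$, with $d_i\vee r_t$ in place of $d_i$.

\begin{lemma}\label{avg}
For $r\ge\varepsilon$ and any set $\mathcal B$ of configurations,
\[
A_tv_R\lesssim v_{R,t},\qquad A_t(\ind_{\min d_i\le r}\,v_R)\lesssim(r/r_t)^{3\alpha}v_{R,t},\qquad A_t(\ind_{\mathcal B}v_R)\lesssim(A_t\ind_{\mathcal B})^{1/2}v_{R,t}.
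\]
\end{lemma}

\begin{proof}
Suppose $|y_i-x_i|\le r_t$ for all $i$. Distinguishing whether $d_i(\bx)\ge4r_t$ or not, we get $v_R(\by)\le Cv_{R,t}(\bx)v_{r_t}(\by)$. Join each $y_i$ to its nearest neighbour. Each component of the resulting graph is a tree with exactly one double edge, and the closest pair is a double edge. Sum over the finitely many graphs and integrate out the leaves one by one. An edge contributes a bounded integral, because $2\alpha<d$. A double edge of length at most $r$ contributes $(r/r_t)^{d-2\alpha}$, and $d-2\alpha=3\alpha$. Since $4\alpha<d$, the same argument bounds $A_tv_{r_t}^2$. The Cauchy--Schwarz inequality gives the last claim.
\end{proof}

\begin{lemma}[Free evolution]\label{free}
For $t\ge\varepsilon^2$, up to negligible kernels,
\[
T_0(t)+\tilde T_0(t)+\sqrt t\,|\nabla\tilde T_0(t)|\lesssim A_t ,
\]
and $|T_0(t)-\tilde T_0(t)|\lesssim(n^2t)^{-1/8}A_t$ between admissible configurations. Moreover $\norm{T_0(t)}_R+\norm{\tilde T_0(t)}_R\lesssim1$ for all $t$, and
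\begin{equation}\label{freediff}
\norm{T_0(t)-\tilde T_0(t)}_R\lesssim(n^2\bar t\,)^{-1/8}\qquad\text{for }t\le R^2 .
\end{equation}
\end{lemma}

\begin{proof}
In the stirring construction each particle is a random walk, so w.o.p.\ it moves less than $r_t/2$. Liggett's inequality \cite[Proposition VIII.1.7]{Li} says that, for symmetric exclusion started from a fixed set, the probability that given distinct sites are all occupied is at most the product of the individual probabilities. Hence $T_0(t)$ has density at most $Ct^{-dj/2}$ on configurations of size $j$. This proves the first bound, the Gaussian case being clear.

Let $f$ be symmetric with $|f|\le1$, and let $f_s$ be its evolution under independent walks. On $f_s$, the generators of independent walks and of exclusion differ by terms
\[
O(n^2)\,[f_s(x,x,\cdot)+f_s(y,y,\cdot)-2f_s(x,y,\cdot)],
\]
one for each pair $x,y$ within jump range. The bracket is a mixed second difference, of size $O((1+n^2s)^{-1})$. By the first bound, the probability of finding such a pair at time $t-s$ is $\lesssim(1+n^2(t-s))^{-1/2}$. Duhamel's formula gives $|T_0(t)f-f_t|\lesssim(n^2t)^{-1/2}$.

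By the local limit theorem, a nearest-neighbour walk spread over its cube is within $C(n^2t)^{-1/2}$ of the heat kernel in total variation. The jumps of rate $2n^{d/2}\beta_y$ add an independent displacement of variance at most $Cn^{-1/2}t$, which costs $Cn^{-1/4}\le C(n^2t)^{-1/8}$. So $T_0(t)(\bx,\cdot)$ and $\tilde T_0(t)(\bx,\cdot)$ are at distance $\lesssim(n^2t)^{-1/8}$ for admissible $\bx$. Both densities satisfy $p_t(\bx,\by)=\int p_{t/2}(\bx,\bz)p_{t/2}(\by,\bz)\,d\bz$. With the density bound, this gives the pointwise comparison.

The bounds on the norms now follow from Lemma \ref{avg}. In \eqref{freediff}, non-admissible endpoints gain a factor $(\varepsilon/\sqrt t)^{3\alpha}$, and at non-admissible starting points $v_{R,t}\lesssim(\varepsilon/\sqrt t)^{2\alpha}v_R$. For $t<\varepsilon^2$, displacements of size $r_t$ change the weights by a power of $\Lambda$.
\end{proof}

\begin{lemma}[Locality]\label{local}
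Assume $|\fc_l|\le n^C$ for $l\le k$. Then $T_k(t)$ has polynomially bounded total variation, and changes the size by an even number of modulus at most $2k$. Up to negligible kernels:
\begin{enumerate}[(i)]
\item $T_k(t)(\bx,\cdot)$ is carried by configurations whose points are all within $r_t$ of $\bx$;
\item if $\bx$ and $\by$ are at distance at least $3r_t$, then
\[
T_k(t)(\bx\cup\by,\cdot)=\sum_lT_l(t)(\bx,\cdot)\otimes T_{k-l}(t)(\by,\cdot),
\]
where $\otimes$ is the image of the product measure under the union of configurations.
\end{enumerate}
\end{lemma}

\begin{proof}
Iterate \eqref{dyson}. Each term has at most $k$ vertices $\cV_l$, of range $C\varepsilon$ and polynomial size, separated by free evolutions. We may discard the event that some particle moves more than $r_t/(2k+2)$ during one of these evolutions. Then (i) holds, and in (ii) the descendants of $\bx$ and of $\by$ never interact.
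\end{proof}

\section{Renormalization estimate}\label{s4}

Let $m_k(t)$ be the total mass that $T_k(t)(\{x\},\cdot)$ gives to configurations of size one. It does not depend on $x$. The constant $\fc_k$ enters $T_k(t)$ only through the term $t\fc_k\cN T_0(t)$, and later constants do not enter. We can therefore define the lattice constants recursively by
\begin{equation}\label{tuning}
m_k(1)=\tilde m_k(1),\qquad 1\le k\le k_* .
\end{equation}
Then $\fc_1=\tilde\fc_1$, and $\fc_1+\dots+\fc_{k_*}=\fc_n^*+\mu$ with $\fc^*_n$ independent of $\mu$. Put
\[
\eta_R(t)=\bar t^{\,\gamma}R^{d/10},\qquad e(t)=(n^2\bar t\,)^{-1/20}.
\]
For $t\le R^2$ we have $\eta_R(t)\ge\bar t^{\,\zeta}$, with equality when $R^2=\bar t$.

\begin{theorem}[Renormalization Estimate]\label{renorm}
For every $k$ we have $\fc_k\prec\varepsilon^{2k\zeta-2}$. Uniformly in $\varepsilon\le R\le1$ and $t\le CR^2$,
\begin{align}
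\norm{T_k(t)}_R+\norm{\tilde T_k(t)}_R&\prec\eta_R(t)^k,\label{bound}\\
\norm{T_k(t)-\tilde T_k(t)}_R&\prec e(t)\,\eta_R(t)^k.\label{diff}
\end{align}
\end{theorem}

By \eqref{chen} it is enough to treat $t\le R^2$. The case $k=0$ is Lemma \ref{free}.

\subsection{Changing the scale}

Let $L=\lceil\exp\sqrt{\log n}\rceil$, so that $L\prec1$. At most $2\sqrt{\log n}+1$ multiplications by $L$ lead from $\varepsilon^2$ to $1$, and $\Lambda^{C\sqrt{\log n}}\prec1$. This gives the following principle for a function $x\ge0$ on $[0,R^2]$:
\begin{equation}\label{iterate}
\begin{gathered}
\text{if }x(t)\prec1\text{ for }t\le L^9\varepsilon^2,\text{ and }x(L\theta)\lesssim x(\theta)+O_\prec(1)\text{ for }\theta\ge L^8\varepsilon^2,\\
\text{then }x\prec1 .
\end{gathered}
\end{equation}

Fix $\theta$ with $\varepsilon^2\le\theta\le R^2/L$. Call $\bx$ \emph{separated} if $\min d_i(\bx)\ge4r_\theta$. For a kernel $E$, let $K(x,dy)$ be its part from size one to size one, and put
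\[
\mathsf m(E)=\sup_x\Big\{\Big|\int K(x,dy)\Big|+\theta^{-1/2}\Big|\int(y-x)K(x,dy)\Big|\Big\},
\]
\[
\mathcal RE=\sum_{i=0}^{L-1}\tilde T_0((L-1-i)\theta)\,E\,\tilde T_0(i\theta).
\]
We omit negligible errors in the rest of this section.

\begin{lemma}\label{step}
Let $E$ be $T_k(\theta)$, $\tilde T_k(\theta)$ or their difference. Then
\begin{align*}
\norm{\mathcal RE}_{R,1}&\lesssim L^\gamma\norm E_{R,1}+L\,\mathsf m(E),\\
\norm{\mathcal RE}_{R,j}&\lesssim L^\gamma\norm E_{R,j}+L\norm{\ind_{\rm sep}E}_{R,j},\qquad j\ge2 .
\end{align*}
\end{lemma}

\begin{proof}
Let $j=1$. Since $K$ has range $r_\theta$, a Taylor expansion of second order gives
\[
\norm{Ke^{i\theta\Delta}f}_\infty\lesssim\big(\mathsf m(E)+(1+i)^{-1}\norm E_{R,1}\big)\norm f_\infty .
\]
The rest of $E(\{x\},\cdot)$ is carried by configurations $\by$ of size $q\ge3$ and diameter at most $2r_\theta$. For these, $v_R(\by)\gtrsim(R/\sqrt\theta)^{q\alpha}$. By Lemmas \ref{avg} and \ref{free},
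\[
\tilde T_0(i\theta)v_R(\by)\lesssim(1+i)^{-q\alpha/2}v_R(\by)\le(1+i)^{\gamma-1}v_R(\by).
\]
Summing over $i$ proves the first bound. For the second, the same lemmas give $\norm{\tilde T_0(i\theta)(1-\ind_{\rm sep})}_R\lesssim(1+i)^{\gamma-1}$. Apply this to the left factor in $\mathcal RE$.
\end{proof}

The value $\alpha=d/5$ was chosen to make the two growth rates in this lemma equal.

Separated configurations reduce to single points. By Lemma \ref{local}, for separated $\bx$,
\begin{equation}\label{tensor}
T_k(\theta)(\bx,\cdot)=\sum_{k_1+\dots+k_j=k}\ \bigotimes_iT_{k_i}(\theta)(\{x_i\},\cdot).
\end{equation}
If each $\by^i$ lies within $r_\theta$ of $x_i$, then $v_R(\bigcup_i\by^i)\le Cv_R(\bx)\prod_iv_R(\by^i)$. So the norm of such a product is at most $C$ times the product of the norms $\norm\cdot_{R,1}$ of its factors.

The masses are controlled by an elementary lemma.

\begin{lemma}\label{additive}
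Let $m:[0,1]\to\RR$ be bounded, and assume $|m(s+t)-m(s)-m(t)|\le K(\overline{s+t})^p$.
\begin{enumerate}[(i)]
\item If $0<p\le1$, then $|m(t)-tm(1)|\lesssim K\bar t^{\,p}$.
\item If $p\ge1$ and $|m|\le K\varepsilon^{2p}$ on $[0,\varepsilon^2]$, then $|m(t)|\lesssim K\bar t^{\,p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) we may assume $m(1)=0$. Then $|m(t)|\le\frac12(|m(2t)|+K)$ for $t\le\frac12$, and $|m(t)|\le|m(1-t)|+K$ for all $t$. Hence $\sup|m|\le3K$. Now iterate $|m(2t)-2m(t)|\le K(\overline{2t})^p$, from $t$ up to $[\frac12,1]$ for (i), and from $t$ down to $[0,\varepsilon^2]$ for (ii).
\end{proof}

\subsection{Proof of \eqref{bound}}

Assume \eqref{bound} and the bound on $\fc_l$ at all orders $l<k$. Note that $\tilde\fc_k\prec\varepsilon^{2k\zeta-2}$ holds by definition.

\emph{Short times.} The operator $\cV^+$ adds two points within $C\varepsilon$ of an existing one. This multiplies $w_R$ by at most $CR^{-d/2}(R/\varepsilon)^{3\alpha}$. The operator $\cV^-$ has coefficients $O(\varepsilon^{-d})$ and removes two points within $C\varepsilon$ of each other. This multiplies $w_R$ by at most $CR^{d/2}(\varepsilon/R)^{2\alpha}$. Therefore
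\begin{equation}\label{vertices}
\norm{\cV^\pm}_R\le C\varepsilon^{-2}\eta_R(0),\qquad \norm{\cV^0}_R\le Cn^{d/2}=C\varepsilon^{-2}\eta_R(0)(\varepsilon/R)^{d/10}.
\end{equation}
Also $\varepsilon^2\fc_l\prec\eta_R(0)^l$ for $l<k$. Iterating \eqref{dyson}, we get
\begin{equation}\label{short}
\norm{T_k(t)-t\fc_k\cN T_0(t)}_R\prec\eta_R(t)^k\qquad\text{for }t\le L^9\varepsilon^2 .
\end{equation}

\emph{The mass.} In \eqref{chen}, the terms $l=k$ and $l=0$ contribute $m_k(s)$ and $m_k(t)$. Bound the other terms with $R^2=\overline{s+t}$. This gives
\begin{equation}\label{defect}
m_k(s+t)-m_k(s)-m_k(t)\prec(\overline{s+t})^{k\zeta}.
\end{equation}
We claim that, in both models,
\begin{equation}\label{mass}
m_k(t)\prec\bar t^{\,k\zeta}.
\end{equation}
Consider first the continuum model. If $k\zeta\ge1$, use \eqref{short} and Lemma \ref{additive}(ii). If $k\zeta<1$, by Lemma \ref{additive}(i) it suffices that $\tilde m_k(1)=O(1)$. For odd $k$ this number is $0$ by parity, except that it is $\mu$ when $d=k=1$. The only other case is $d=3$, $k=2$. There
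\[
\tilde m_2(1)=3g\int_0^1\big(\chi\mathfrak a_n-\EE X_s(0)^2\big)\,ds,
\]
where $X$ solves $\partial_tX=\Delta X+\sqrt\chi\,\varrho_n*\xi$ with $X_0=0$. In Fourier variables, the integrand is bounded by $C+C\sum_{p\in\ZZ^3\setminus0}|p|^{-2}e^{-8\pi^2|p|^2s}\le Cs^{-1/2}$. This proves \eqref{mass} for the continuum model.

For the lattice model and $k\le k_*$, \eqref{mass} follows from \eqref{tuning} and Lemma \ref{additive}(i). Then \eqref{short}, with $t=\varepsilon^2$ and $R=\varepsilon$, gives $\fc_k\prec\varepsilon^{2k\zeta-2}$. For $k>k_*$ we have $\fc_k=0$, and Lemma \ref{additive}(ii) applies. In particular, \eqref{bound} holds for $t\le L^9\varepsilon^2$.

\emph{Long times.} Let $\theta\ge L^8\varepsilon^2$. Apply \eqref{chen} to $L$ intervals of length $\theta$, and merge consecutive factors $T_0$. We obtain
\begin{equation}\label{split}
T_k(L\theta)=\sum_{i=0}^{L-1}T_0((L-1-i)\theta)\,T_k(\theta)\,T_0(i\theta)+Q_k .
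\end{equation}
Here $Q_k$ is a sum of at most $L^k$ products, each with a bounded number of factors, all of order less than $k$. Thus $\norm{Q_k}_R\prec\eta_R(\theta)^k$. By \eqref{freediff}, the first sum differs from $\mathcal RT_k(\theta)$ by a kernel of norm
\begin{equation}\label{replace}
\lesssim L(n^2\theta)^{-1/8}\norm{T_k(\theta)}_{R,j}\le\norm{T_k(\theta)}_{R,j}.
\end{equation}
By reflection symmetry, the first moment of $K(x,\cdot)$ vanishes around $x$ in the continuum model, and around the center of the cube of $x$ in the lattice model. Hence $\mathsf m(T_k(\theta))\le C|m_k(\theta)|\prec\eta_R(\theta)^k$.

Lemma \ref{step} now shows that $x(t)=\norm{T_k(t)}_{R,1}/\eta_R(t)^k$ satisfies \eqref{iterate}. This proves \eqref{bound} for $j=1$. Then \eqref{tensor} gives $\norm{\ind_{\rm sep}T_k(\theta)}_R\prec\eta_R(\theta)^k$, and the same iteration works for each $j\ge2$. \qed

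\subsection{Proof of \eqref{diff}}

\emph{First order.} Let $\mathfrak n=n^2t$. By \eqref{bound} we may assume $\mathfrak n\ge4$. Put $\tau=\varepsilon^2\mathfrak n^{1/2}$ and write
\[
T_1(t)(\bx,d\by)=\int_0^tds\iint T_0(t-s)(\bx,d\bz)\,\cV_1(\bz,d\bz')\,T_0(s)(\bz',d\by).
\]
The ranges $s\le\tau$ and $s\ge t-\tau$ contribute $T_0(t-\tau)T_1(\tau)$ and $T_1(\tau)T_0(t-\tau)$. Their norms are $\prec\eta_R(\tau)\le e(t)\eta_R(t)$. In the middle range, the term $\fc_1\cN$ is handled by \eqref{freediff}, since $\fc_1=\tilde\fc_1=O(1)$. For the other terms, Lemma \ref{avg} and \eqref{vertices} give, in both models,
\[
\norm{\,|\cV^+|A_s}_R+\norm{A_s|\cV^-|\,}_R+(R/\varepsilon)^{d/10}\norm{A_s|\cV^0|\,}_R\lesssim R^{d/10}s^{\gamma-1}.
\]
We used that $\cV^-$ and $\cV^0$ vanish unless two points are within $C\varepsilon$. The right side integrates to $C\eta_R(t)$. So $\cV^0$ contributes $\lesssim e(t)\eta_R(t)$, and in the terms $\cV^\pm$ we may make relative errors of order $e(t)$. We make three.

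First, we may remove or restore the part where two points are within $C\varepsilon$ in $\bx$, in $\by$, or in $\bz$, not counting the pair deleted by $\cV^-$. By Lemma \ref{avg} this part gains a factor $(\varepsilon/\sqrt\tau)^{2\alpha}\le\mathfrak n^{-1/10}$. Indeed, for $\bx$ use the ratio $v_{R,t-s}/v_R$. For $\by$, and for $\bz$ in the term $\cV^+$, use the second inequality of the lemma. For $\bz$ in the term $\cV^-$, two close pairs have probability $\lesssim(\varepsilon/r_{t-s})^{2d}$, so the third inequality improves the exponent $3\alpha$ to $d=5\alpha$. This disposes of the admissibility constraints, of the indicator in $\cV^+$, and of the terms with $\lambda$ in $\cV^-$.

Second, by Lemma \ref{free} we may replace $T_0$ by $\tilde T_0$. The relative error is $\lesssim\mathfrak n^{-1/16}$.

Third, we may move the arguments of the heat kernels by $O(\varepsilon)$. The relative error is $\lesssim\mathfrak n^{-1/4}$.

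After these changes the two models give the same expression. The vertex $\cV^+$ becomes $\tilde\cV^+$, because $2\sum\lambda_{y,z}=g$. Both vertices $\cV^-$ delete a pair with weight $\chi\delta(z_i-z_k)$, because $4\sum\beta_y=\chi$. This proves \eqref{diff} for $k=1$.

\emph{Higher orders.} Let $k\ge2$, assume \eqref{diff} at lower orders, and let $E(t)=T_k(t)-\tilde T_k(t)$. Each product of lower-order factors now differs between the two models by an extra factor $e$. So $m_k-\tilde m_k$ satisfies \eqref{defect} with right side $n^{-1/10}(\overline{s+t})^p$, where $p=k\zeta-\frac1{20}$. If $k\le k_*$, then $0<p<1$ and the difference vanishes at $t=1$. If $k>k_*$, then $p>1$. In both cases Lemma \ref{additive} gives $m_k(t)-\tilde m_k(t)\prec e(t)\bar t^{\,k\zeta}$. Consequently
\[
\mathsf m(E(\theta))\le|m_k(\theta)-\tilde m_k(\theta)|+C\varepsilon\theta^{-1/2}|m_k(\theta)|\prec e(\theta)\eta_R(\theta)^k .
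\]
Subtract the two versions of \eqref{split}, and use \eqref{bound} in the first expression in \eqref{replace}. This gives
\[
\norm{E(L\theta)-\mathcal RE(\theta)}_R\prec e(\theta)\eta_R(\theta)^k .
\]
Since $k\gamma-\frac1{20}\ge\gamma$, Lemma \ref{step} shows that $\norm{E(t)}_{R,1}/(e(t)\eta_R(t)^k)$ satisfies \eqref{iterate}. For short times we only need \eqref{bound}, because $1/e(t)\prec1$ there. Finally, \eqref{tensor} bounds $\ind_{\rm sep}E(\theta)$, and the same iteration applies to $j\ge2$. \qed

\section{A priori estimate}\label{s5}

Everything in this section holds for both models, unless stated otherwise. Let $P_t$ be the free semigroup of one particle, seen as a convolution on $\TT$. Duhamel's formula reads
\begin{equation}\label{duhamel}
\Phi_t=P_{t-s}\Phi_s+X_{s,t}+V_{s,t},\qquad V_{s,t}=\int_s^tP_{t-r}\mathcal D_r\,dr .
\end{equation}
Here $X_{s,t}$ is the stochastic convolution with the martingale part. The drift is $\mathcal D=\tilde\fc\Phi-g\Phi^3$ in the continuum model, and
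\[
\mathcal D(x)=\fc\,\Phi(x)-2\sum\lambda_{y,z}\Phi(x)\Phi(x+\varepsilon y)\Phi(x+\varepsilon z)
\]
in the lattice model.

\subsection{The remainder of the expansion}

Let $1\le B\le n^C$. We call $f$ \emph{$(B,R)$-bounded} if $f(\bx)\prec B^{|\bx|}v_R(\bx)$ for each size. For $\tau\le CR^2$ put
\[
q=(\bar\tau/R^2)^\gamma\max\{B^2R^2,\ B^{-2}R^{2-d}\}.
\]
We call $(B,R)$ \emph{suitable for time $\tau$} if $q\le n^{-c}$ for a fixed $c>0$. Since $T_k$ changes the size by at most $2k$, Theorem \ref{renorm} shows that, for $t\le\tau$ and $(B,R)$-bounded $f$,
\begin{equation}\label{action}
T_k(t)f\prec q^kB^{|\bx|}v_R,\qquad (T_k(t)-\tilde T_k(t))f\prec e(t)\,q^kB^{|\bx|}v_R .
\end{equation}

\begin{lemma}\label{expand}
Suppose that, on $[s,s+\tau]$, $S$ is a finite sum of functions that are bounded for pairs suitable for time $\tau$. Given $j$ and $D$, for all large $K$,
\begin{equation}\label{expansion}
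S_{s+t}=T^{\le K}(t)S_s+O(n^{-D})\qquad\text{on size }j,\text{ for }t\le\tau .
\end{equation}
If there is a single pair $(B,R)$ and $\tau=CR^2$, then $\norm{\EE V_{s,s+t}}_\infty\prec R^2B^3$.
\end{lemma}

\begin{proof}
Differentiate $T^{\le K}(t-r)S_{s+r}$ in $r$. By \eqref{hier} and \eqref{dyson}, the error in \eqref{expansion} is
\[
\sum_{k\le K<k+l}\int_0^tT_k(t-r)\cV_lS_{s+r}\,dr .
\]
Only $l\le4$ occurs, and $\cV_l$ costs a power of $n$ that does not depend on $K$. By \eqref{action} the error is $\prec n^{C_j}q^{K-3}$.

For the last claim, $\EE V_{s,s+t}$ is the sum of the terms $k\ge1$ in \eqref{expansion} at size one. The term $k=1$ sees only size three, apart from a contribution $\prec tB$ of $\fc_1$. So it is $\prec R^2B^3$. A term $k\ge2$ sees only sizes at least one, so it is $\prec\max\{R^{2\zeta},B^2R^2\}^kB$. This is $\prec R^2B^3$ too, because $R^{4\zeta}\le B^2R^2\le1$ by suitability.
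\end{proof}

\subsection{Good states}

Fix $\nu=10^{-13}$ and $N=\lfloor n^\nu\rfloor$. Define finitely many scales by
\[
\rho_i=N^{i/2-1/\nu},\qquad \theta_0=0,\qquad\theta_i=\rho_i^2\quad(i\ge1).
\]
Then $\rho_0/\varepsilon\to1$. Let $I$ be the index for which $H:=\theta_I=N^{-100}$. Put $\ell=n^{-d/4}$ in the lattice model and $\ell=0$ in the continuum model. Define
\begin{gather*}
\omega(r)=\ell r^{-d/2}+r^{-d/6},\qquad\omega_i=\omega(\rho_i),\qquad b_i=N^7\rho_i^2\omega_i^3,\\
\psi_i(u)=\min\{\rho_i^{1-d/3}\bar u^{-d/12},\ \rho_i\bar u^{-d/4}\}.
\end{gather*}
The number $\omega(r)$ bounds the typical size of the field averaged on scale $r$. Its first term comes from the conservative noise. We have $\omega_i\le2\rho_i^{-d/4}$ and $N^{1/12}\le\omega_i/\omega_{i+1}\le N^{3/4}$. For $i\le I$ it follows that $b_i\le8N^{-5}\rho_i^{1-d/2}$, and therefore
\begin{equation}\label{small}
b_i+Nb_{i-1}\le\rho_{i+1}^{1-d/2}=\psi_{i+1}(\theta_{i+1})\le\omega_{i+1},\qquad b_{-1}:=0 .
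\end{equation}
Likewise, $(B,\rho_{i+1})$ is suitable for time $C\theta_{i+1}$ whenever $\omega_i\le B\le N^2\omega_i$.

Since $d/2\le1+d/6$, we also have
\begin{equation}\label{integral}
\int_0^{C\theta_i}(\overline{u+r})^{-d/2}\,dr\le C'\psi_i(u)^2 .
\end{equation}
For $t-s\le C\theta_i$, this integral bounds the part of the quadratic variation of $P_uX_{s,t}(x)$ that comes from the flips, or from $\xi$. By the energy identity for the discrete heat equation, the exchanges contribute at most $C\ell^2\bar u^{-d/2}$. The jumps are at most $C\ell\bar u^{-d/4}$. The Burkholder--Rosenthal inequality gives, for any initial state,
\begin{equation}\label{mart}
\norm{P_uX_{s,t}}_\infty\prec\ell\bar u^{-d/4}+\psi_i(u),\qquad t-s\le C\theta_i,\quad u\le1 .
\end{equation}

An initial law $\pi$ is \emph{simple} if it is a product measure in the lattice model, or a point mass at a continuous function in the continuum model. We identify states with point masses. Let $G_0(\pi)$ be the essential supremum of $\norm{\Phi_0}_\infty$, and let
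\[
G_l(\pi)=\norm{\EE_\pi P_{\theta_l}\Phi_{\theta_l}}_\infty\quad(l\ge1),\qquad
\cG_i(M)=\{\pi\text{ simple}:\ G_l(\pi)\le M\omega_l\text{ for all }l\le i\}.
\]
The point of this definition is that $G_l(\Phi_t)=\norm{\EE[P_{\theta_l}\Phi_{t+\theta_l}|\cF_t]}_\infty$ can be estimated by Jensen's inequality.

A \emph{polynomial} is a function $f(\Phi)=\int\Phi_\bx\,f(d\bx)$, where $f$ is a signed measure of polynomially bounded total variation on configurations of bounded size. Its support is the set of points of $\TT$ involved. Products of polynomials are polynomials.

\begin{proposition}[A priori estimate]\label{apriori}
Let $0\le i\le I$, $C\ge1$, and $M=N^\kappa$ with $0<\kappa<1$. The following hold uniformly in $\pi\in\cG_i(M)$ and $s\le t\le C\theta_{i+1}$.
\begin{enumerate}[(a)]
\item $\norm{P_u(V_{s,t}-\EE V_{s,t})}_\infty\prec\psi_{i+1}(u)$ for $0\le u\le1$.
\item $G_l(\Phi_t)\prec M\omega_l$ for $l\le i$. If $t\ge2\theta_i$, then $\norm{\EE\Phi_t}_\infty\prec M\omega_i$ and $G_l(\Phi_t)\prec\omega_l+M\omega_i$.
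\item $S_t$ is $(NM\omega_i,\rho_{i+1})$-bounded for $t\ge\theta_i$, and $(M\omega_i,\rho_{i+1})$-bounded for $t\ge\theta_{i+1}$.
\item $\norm{\EE V_{s,t}}_\infty\prec b_i$ for $s\ge\theta_i$.
\item Let $\epsilon>0$ and let $f,f'$ be polynomials. If their supports are at distance at least $n^\epsilon\rho_{i+1}$, then the covariance of $f(\Phi_t)$ and $f'(\Phi_t)$ is negligible. For each $D$ there is a polynomial $Q$, independent of $\pi$ and supported within $n^\epsilon\rho_{i+1}$ of the support of $f$, such that $\EE f(\Phi_t)=\EE Q(\Phi_0)+O(n^{-D})$.
\end{enumerate}
\end{proposition}

We will use (a) together with \eqref{mart}, Hoeffding's inequality for $\Phi_0$, and Jensen's inequality. For $u\le\theta_{i+1}$ and $l\le i$ they give
\begin{equation}\label{fluct}
\norm{P_u(\Phi_t-\EE\Phi_t)}_\infty\prec\omega(\bar u^{1/2}),\qquad G_l(\Phi_t)\prec\omega_l+\norm{P_{\theta_l}\EE\Phi_{t+\theta_l}}_\infty .
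\end{equation}
Only the case $u\le\theta_{i+1}$ of (a) is needed for this.

\subsection{Proof of Proposition \ref{apriori}}

We use induction on $i$, for all $\kappa$ and $C$ at once. We first prove (a) for $u\le\theta_{i+1}$, and return to larger $u$ at the end. Write $\theta=\theta_i$, and let $M'=N^{\kappa'}$ with $\kappa<\kappa'<\min\{1,\kappa+\frac14\}$.

\emph{The first scale.} Let $i=0$. As long as $\norm{\Phi_t}_\infty\le n^\epsilon M\omega_0$, we have $\norm{\mathcal D_t}_\infty\prec(n^\epsilon M\omega_0)^3$, because $\fc\prec\omega_0^2$. For small $\epsilon$ this implies $\norm{V_{s,t}}_\infty\le b_0$. The assumed bound on $\Phi_t$ is automatic in the lattice model. In the continuum model it holds w.o.p.\ by a continuity argument, since the Gaussian field satisfies $\sup_t\norm{X_{0,t}}_\infty\prec\omega_0$. With \eqref{small}, this gives (b), (c), (d), and (a) for $u\le\theta_1$.

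\emph{A stopping argument.} Let $i\ge1$, and let $\tau$ be the first integer $k$ with $\Phi_{k\theta}\notin\cG_{i-1}(M')$. Take $\theta\le s\le t\le C\theta_{i+1}$ and $u\le\theta_{i+1}$. Cut $[s,t]$ into the intervals $[s_k,t_k]=[s,t]\cap[k\theta,(k+1)\theta]$. Then $P_uV_{s,t}=\sum_kP_{u+t-t_k}V_{s_k,t_k}$. Put
\[
Y_k=\ind_{\tau\ge k}\,P_{u+t-t_k}V_{s_k,t_k}.
\]
The event $\{\tau\ge k\}$ belongs to $\cF_{(k-1)\theta}$. Apply (a) and (d) at level $i-1$, starting from time $(k-1)\theta$. The conditional mean of $Y_k$ is $\prec b_{i-1}$, and its centered part is $\prec\psi_i(u+t-t_k)$. The centered parts are martingale differences along even $k$ and along odd $k$. By \eqref{integral},
\[
\sum_k\psi_i(u+t-t_k)^2\le2\psi_i(u)^2+\sum_{1\le k\le CN}\theta(u+k\theta)^{-d/2}\le C'\psi_{i+1}(u)^2 .
\]
Burkholder's inequality and \eqref{small} now give
\begin{equation}\label{stopped}
\ind_{\tau\ge k}\norm{P_uV_{s,t}}_\infty\prec\psi_{i+1}(u)\qquad\text{for }\theta\le s\le t\le(k+1)\theta .
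\end{equation}

We claim that $\tau>CN$ w.o.p. By (b) at level $i-1$, $\tau\ge2$ w.o.p. Let $k\ge2$. By \eqref{duhamel},
\[
P_\theta\Phi_{(k-1)\theta}=P_{(k-1)\theta}\Phi_\theta+P_\theta(X+V)_{\theta,(k-1)\theta}.
\]
The assumption $G_i(\pi)\le M\omega_i$ and \eqref{fluct} at level $i-1$ give $\norm{P_\theta\Phi_\theta}_\infty\prec M\omega_i$. With \eqref{mart}, \eqref{stopped} and Jensen's inequality we get
\[
\ind_{\tau\ge k-1}\,G_i(\Phi_{(k-2)\theta})\prec M\omega_i .
\]
On $\{\tau\ge k-1\}$, apply level $i-1$ starting from time $(k-2)\theta$. For $l<i$, part (d) bounds the conditional mean of $\Phi_{k\theta+\theta_l}$ by $G_i(\Phi_{(k-2)\theta})+O_\prec(b_{i-1})$. So \eqref{fluct} gives
\[
\ind_{\tau\ge k-1}\,G_l(\Phi_{k\theta})\prec\omega_l+M\omega_i\le2M\omega_l .
\]
The constants do not depend on $k$, and $M'/M$ is a power of $N$. Hence $\PP(\tau=k)$ is negligible, which proves the claim.

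We may now drop the indicators. This proves (a) for $u\le\theta_{i+1}$, the interval $[0,\theta]$ being covered by level $i-1$. It also gives $\norm{\EE V_{\theta,t}}_\infty\prec Nb_{i-1}\le\omega_i$. Since $\EE\Phi_t=P_{t-\theta}\EE\Phi_\theta+\EE V_{\theta,t}$, part (b) follows from \eqref{fluct} when $t\ge2\theta$ or $l=i$. The remaining case of (b) is part of level $i-1$.

\emph{Proof of (c) and (d).} Let $i\ge1$ and $B=M\omega_i$. By (b), $\Phi_{t-\theta}\in\cG_{i-1}(M')$ w.o.p. Conditioning at time $t-\theta$ shows that $S_t$ is $(M'\omega_{i-1},\rho_i)$-bounded. This implies the first part of (c). Lemma \ref{expand} then gives (d).

It remains to remove the factor $N$. Let $t\ge2\theta$ and $\min d_k(\bx)\ge N^{1/4}\rho_i$. By (e) at level $i-1$, up to a negligible error,
\[
S_t(\bx)=\EE\prod_k\EE[\Phi_t(x_k)|\cF_{t-2\theta}].
\]
Each factor is bounded by $G_i(\Phi_{t-2\theta})+O_\prec(b_{i-1})\prec B$. Thus $S_t(\bx)\prec B^{|\bx|}$ for these configurations. We claim that, for some $c>0$ and every integer $m\ge0$,
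\[
S_t\prec\big(B^{|\bx|}+n^{-cm}(NB)^{|\bx|}\big)v_{\rho_{i+1}}\qquad\text{for }t\ge(1-2^{-m-1})\theta_{i+1}.
\]
The case $m=0$ is known. To pass from $m$ to $m+1$, apply \eqref{expansion} over a time $2^{-m-2}\theta_{i+1}$. The terms $k\ge1$ gain a factor $n^{-c}$, by \eqref{action}. In the term $k=0$, the configurations just considered contribute $\prec B^{|\bx|}$. The other configurations gain a factor $N^{-3\alpha/4}$, by Lemma \ref{avg}. This proves the claim. Taking $m$ large, depending on the size, gives (c).

\emph{Proof of (e).} From here on $i\ge0$. Part (e) is known for $t\le\theta$: by induction if $i\ge1$, and because $\pi$ is simple if $i=0$. For $t\ge\theta$, part (c) and Lemma \ref{expand} give $S_t=T^{\le K}(t-\theta)S_\theta+O(n^{-D})$. Lemma \ref{local}(i) and part (e) at time $\theta$ produce $Q$. For distant $\bx$ and $\by$, Lemma \ref{local} and part (e) at time $\theta$ give
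\[
S_t(\bx\cup\by)=\sum_{k+k'\le K}T_k(t-\theta)S_\theta(\bx)\cdot T_{k'}(t-\theta)S_\theta(\by)+O(n^{-D}).
\]
By \eqref{action}, this is $S_t(\bx)S_t(\by)+O(n^{-D})$ for large $K$.

\emph{Spatial averaging.} The factorization in (e) extends to several times $t_1\le\dots\le t_p$. Consider $\prod_kf_k(\Phi_{t_k})$ and $\prod_kf'_k(\Phi_{t_k})$, where the two families of polynomials have supports at distance $n^\epsilon\rho_{i+1}$. By (b), $\Phi_{t_{p-1}}\in\cG_i(M')$ w.o.p. Condition at time $t_{p-1}$ and use (e) with $M'$ and $\epsilon/2$. This replaces $f_p$, $f'_p$ and $f_pf'_p$ by polynomials $Q$, $Q'$ and $QQ'$ in $\Phi_{t_{p-1}}$, with slightly larger supports. By induction on $p$, the covariance is negligible.

Let $Z=P_{\theta_{i+1}}(V_{s,t}-\EE V_{s,t})$. We know that $Z\prec\rho_{i+1}^{1-d/2}$. Up to a negligible error, $Z(x)$ is a centered time integral of polynomials supported within $C\Lambda\rho_{i+1}$ of $x$. So $\EE\prod_{k\le p}Z(x_k)$ is negligible unless every $x_k$ is within $n^\epsilon\rho_{i+1}$ of another point. For $u\ge2\theta_{i+1}$, such tuples have mass at most $C(n^\epsilon\rho_{i+1}/\sqrt u)^{dp/2}$ under $P_{u-\theta_{i+1}}^{\otimes p}$. Hence $P_{u-\theta_{i+1}}Z\prec\rho_{i+1}u^{-d/4}$. For $\theta_{i+1}\le u\le2\theta_{i+1}$ this bound is trivial. This completes the proof of (a). \qed

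\subsection{Initial conditions}

\begin{corollary}\label{fromzero}
Suppose the initial law is in $\cG_i(M)$, or that $\norm{\Phi_0}_\infty\le n$ and $\Phi_0\in\cG_i(M)$ w.o.p. Suppose $S_0$ is $(B,R)$-bounded, where $R\ge\rho_{i+1}$ and the pair is suitable for time $C\theta_{i+1}$. Then \eqref{expansion} holds with $s=0$ for $t\le C\theta_{i+1}$.
\end{corollary}

\begin{proof}
Let $l\le i$ and assume that $S$ is $(B,R)$-bounded on $[0,\theta_l]$. This is true for $l=0$. On $[\theta_l,C\theta_{l+1}]$ we have the bound (c) at level $l$. So Lemma \ref{expand} applies on $[0,C\theta_{l+1}]$. By \eqref{action}, $S$ is $(B,R)$-bounded on this interval.
\end{proof}

\begin{corollary}\label{initial}
\begin{enumerate}[(i)]
\item In the lattice model, $\pi_n\in\cG_I(N^{2/3})$. Under this law, $\norm{\EE\Phi_t}_\infty\prec1$ and $\norm{\EE V_{s,t}}_\infty\prec\bar t^{\,\gamma}$ for $s\le t\le C\theta_{I+1}$.
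\item In the continuum model, suppose $\norm f_\infty\le n^{d/6}$ and $\norm{e^{u\Delta}f}_\infty\le N^{3/4}u^{-d/12}$ for $u\le1$. Then $f\in\cG_I(N^{4/5})$, and $\norm{\EE_fV_{0,\theta_i}}_\infty\prec N^7\theta_i^{1/4}$ for $i\le I$.
\end{enumerate}
\end{corollary}

\begin{proof}
Both laws are good at level $0$. Assume they are good at level $i$. In (i), $S_0$ is $(1,1)$-bounded. Corollary \ref{fromzero} gives $\EE\Phi_t=P_t\EE\Phi_0+O_\prec(\bar t^{\,\gamma})$ for $t\le C\theta_{i+1}$. In (ii), part (d) gives $\norm{\EE V_{0,\theta_{i+1}}}_\infty\prec\sum_{l\le i}b_l$, and $b_l\le N^7\rho_l^{1/2}\le1$ because $\ell=0$. In both cases the bound on $G_{i+1}$ follows.
\end{proof}

\section{Tightness and convergence}\label{s6}

From now on $\Phi$ is the lattice field started from $\pi_n$, and $M=N^{2/3}$. Put
\[
\vartheta=n^{-1/2},\qquad\phi_t=e^{\vartheta\Delta}\Phi_t,\qquad s_m=2mH,\qquad h=H^{1000}.
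\]
Note that $h$ is one of the $\theta_i$, that $H/h$ is an integer, and that $h\ge n^{-1/4}$. All times are at most $T+1$. Let $\Theta_{s,t}$ be the flow of \eqref{spde}, driven by an independent noise.

We use the H\"older--Besov norms $\norm f_{-\beta}=\sup_{u\le1}u^{\beta/2}\norm{e^{u\Delta}f}_\infty$. Let $\cC$ be the closure of the smooth functions for $\beta=\beta_0:=\frac d6+\frac1{100}$. The generator $\mathsf A$ of the lattice semigroup $P$ satisfies $\norm{\mathsf Ae^{u\Delta}f}_\infty\le Cu^{-1}\norm f_\infty$. Writing $f=P_uf-\int_0^u\mathsf AP_sf\,ds$, we obtain, for $0<\beta'<\beta<1$,
\begin{equation}\label{besov}
\norm{e^{u\Delta}f}_\infty\le\frac Cu\int_0^u\norm{P_sf}_\infty\,ds,\qquad\norm{(P_u-1)f}_{-\beta}\le Cu^{(\beta-\beta')/2}\norm f_{-\beta'} .
\end{equation}
The second bound also holds for $e^{u\Delta}$.

\subsection{The process stays good}

Fix $\mathsf R\ge1$ and let $\cA_m=\{\norm{\phi_{s_l}}_\cC\le\mathsf R\text{ for all }l\le m\}$. We say that a statement holds w.o.p.\ on $\cA_m$ if the probability that $\cA_m$ occurs and the statement fails is negligible.

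\begin{lemma}\label{stay}
Let $t\in[s_m,s_{m+1}]$. Then, w.o.p.\ on $\cA_m$, we have $\Phi_{s_m}\in\cG_I(M)$, $\Phi_t\in\cG_{I-1}(M)$, and
\begin{gather*}
\norm{\Phi_t-\phi_t}_{-9/10}\le n^{-1/30},\qquad\norm{\phi_t-P_{t-s_m}\phi_{s_m}}_\cC\le N^{-1/3},\\
\norm{\phi_t}_{-d/6}\le N^{3/4},\qquad\norm{\phi_t}_\infty\le n^{d/6}.
\end{gather*}
\end{lemma}

\begin{proof}
We use induction on $m$. The exceptional probabilities add up, so they remain negligible. For $m\ge1$ apply Proposition \ref{apriori} at level $I$ from time $s_{m-1}$. For $m=0$ apply it from time $0$, together with Corollary \ref{initial}(i). In both cases $G_l(\Phi_t)\prec\omega_l+M\omega_I$, which gives $\Phi_t\in\cG_{I-1}(M)$ w.o.p. Moreover, for $u\le1$,
\begin{align}
\norm{P_u\Phi_t}_\infty&\prec\omega(\bar u^{1/2})+M\omega_I,\label{size}\\
\norm{P_u(\Phi_t-P_{t-s_m}\Phi_{s_m})}_\infty&\prec\ell\bar u^{-d/4}+\psi_{I+1}(u)+N^{-9}.\label{incr}
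\end{align}
By \eqref{besov}, both bounds hold with $e^{u\Delta}$ in place of $P_u$.

From \eqref{size} we get the bound on $\norm{\phi_t}_\infty$, and $\norm{\Phi_t}_{-3/4}\prec N^{26}$. Hence $\norm{\Phi_t-\phi_t}_{-9/10}\prec\vartheta^{3/40}N^{26}$, which gives the first inequality. The second follows from \eqref{incr}, because
\begin{equation}\label{psinorm}
\ell\vartheta^{-d/4}=n^{-d/8},\qquad\sup_uu^{\beta_0/2}\psi_i(u)\le\rho_i^{1/100}.
\end{equation}
In particular $\norm{\phi_t}_\cC\le\mathsf R+1$. For the third, use \eqref{size} when $u\le H$. When $u\ge H$, use $u^{d/12}\norm{e^{u\Delta}\phi_t}_\infty\le(\mathsf R+1)H^{-1/200}=(\mathsf R+1)N^{1/2}$.

Finally, \eqref{incr} and Jensen's inequality give $G_I(\Phi_{s_m})\le\norm{P_{2H}\Phi_{s_m}}_\infty+O_\prec(\omega_I)$. The value $P_{2H}\Phi(x)$ is the integral of $\Phi$ against a probability density that is constant on cubes and has $BV$ norm $O(H^{-1/2})$. By interpolation, this functional has norm $O(H^{-\beta/2})$ with respect to $\norm\cdot_{-\beta}$, for $0<\beta<1$. Splitting $\Phi=\phi+(\Phi-\phi)$, we find $\norm{P_{2H}\Phi_{s_m}}_\infty\le C\mathsf RN^{1/2}\omega_I+1$. So $G_I(\Phi_{s_m})\le M\omega_I$ w.o.p.
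\end{proof}

\subsection{One replacement}

\begin{lemma}\label{onestep}
Let $t\in[s_m,s_{m+1})$ be a multiple of $h$, and $\phi'=\Theta_{t,t+h}\phi_t$.
\begin{enumerate}[(i)]
\item W.o.p.\ on $\cA_m$, $\norm{\phi_{t+h}-\phi_t}_\cC+\norm{\phi'-\phi_t}_\cC\le H^4$ and $\norm{\phi'}_{-d/6}\le N$.
\item Let $t>s_m$. Let $U:\cC\to[-1,1]$ be an $\cF_{t-h}$-measurable function that vanishes off $\cA_m$. Suppose its derivatives up to order $J=500$ are $\lesssim1$ on the ball of radius $\mathsf R+2$. Then
\[
|\EE U(\phi_{t+h})-\EE U(\phi')|\lesssim h^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $i$ be the index with $\theta_i=h$.

(i) By Lemma \ref{stay} and \eqref{besov}, $\norm{(P_h-1)\phi_t}_\cC\le Ch^{1/200}N=CH^5N$, and the same holds for $e^{h\Delta}$. It remains to bound $X$ and $V$ in \eqref{duhamel}. For the lattice model, use \eqref{mart} and parts (a) and (d) at level $i$, starting from time $t-h$. If $t=0$, start from $\pi_n$ and use Corollary \ref{initial}(i) in place of (d). For the continuum model, $\phi_t$ satisfies the assumptions of Corollary \ref{initial}(ii), and we use that corollary in place of (d). By \eqref{psinorm}, the contribution is $\prec(Nh)^{1/200}$ in $\cC$. In the norm $\norm\cdot_{-d/6}$ it is $\prec1$.

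(ii) We condition on $\cF_{t-h}$. Outside an event of negligible probability, we may assume that $\norm{\phi_{t-h}}_\cC\le\mathsf R+1$ and $\Phi_{t-h}\in\cG_{I-1}(M)$. By Markov's inequality, we may also assume that $\phi_t$ is good for the continuum model with overwhelming conditional probability.

We first compare moments. Let $S_r$ denote the conditional correlation functions of $\Phi_r$. By (c) at level $i-1$, they are $(B,R)$-bounded for $r\in[t,t+h]$, with $B=M\omega_{i-1}\le h^{-1}$ and $R=\sqrt h$. This pair is suitable for time $h$. For such $r$ and $|\bx|=j$,
\begin{equation}\label{diagonal}
\EE\Big[\prod_k\phi_r(x_k)\Big|\cF_{t-h}\Big]=\tilde T_0(\vartheta)S_r(\bx)+O_\prec(n^{-1/4}B^jv_R(\bx)).
\end{equation}
Indeed, write the product as an integral against heat kernels. The admissible configurations give the main term. If $p\ge2$ variables share a cube, integrating out $p-1$ of them gives a factor $(C\varepsilon^d\vartheta^{-d/2})^{p-1}$, while $\Phi^p$ equals $n^{dp/4}$ or $n^{d(p-1)/4}\Phi$. The product of the numerical factors is at most $Cn^{-d/4}$. What remains is an average of $|S_r|$ around a subconfiguration of $\bx$, and Lemma \ref{avg} bounds it.

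By \eqref{diagonal}, the moments of $\phi_t$ are $(B,R)$-bounded, so Corollary \ref{fromzero} applies to the continuum model started from $\phi_t$. Lemma \ref{expand} applies to the lattice model. Up to the error in \eqref{diagonal}, the conditional moments of $\phi'$ and of $\phi_{t+h}$ are therefore
\[
\tilde T^{\le K}(h)\tilde T_0(\vartheta)S_t\qquad\text{and}\qquad\tilde T_0(\vartheta)T^{\le K}(h)S_t .
\]
By \eqref{action}, replacing $T$ by $\tilde T$ produces a relative error $e(h)$. Next, write \eqref{chen} for $\tilde T_k(h+\vartheta)$ in both orders. The commutator of $\tilde T_k(h)$ and $\tilde T_0(\vartheta)$ is then a sum of products that contain a factor $\tilde T_l(\vartheta)$ with $l\ge1$. It produces a relative error $(\vartheta/h)^\gamma$. Altogether, the moments of order $j$ differ by $O_\prec(n^{-1/40}B^jv_R)$. As in Lemma \ref{avg}, the integral of $v_R$ is bounded.

Now let $\varsigma=h^{500}$. By \eqref{besov} and the bounds in $\norm\cdot_{-d/6}$, applying $e^{\varsigma\Delta}$ moves $\phi_{t+h}$ and $\phi'$ by at most $h^2$ in $\cC$, w.o.p. After this smoothing, replace $U$ by its Taylor polynomial of degree $J-1$ at $\phi_{t-h}$. By (i), the error is $\lesssim H^{4J}=h^2$. Evaluated at $e^{\varsigma\Delta}f$, the Taylor polynomial has the form
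\[
\sum_{j<J}\int K_j(\bx)\prod_kf(x_k)\,d\bx,
\]
with $\cF_{t-h}$-measurable kernels $|K_j|\le\varsigma^{-2J}$. So the two conditional expectations of this polynomial differ by $O_\prec(\varsigma^{-2J}h^{-J}n^{-1/40})$. This is less than $h^2$ by the choice of $\nu$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $m_*=\lceil T/2H\rceil$, and give $\cC^{m_*+1}$ the maximum norm. Let $F:\cC^{m_*+1}\to[-1,1]$ have derivatives $\lesssim1$ up to order $J$. Assume that $F(\phi_{s_0},\dots,\phi_{s_m},\cdot)$ vanishes off $\cA_m$, for every $m$. We claim that
\begin{equation}\label{lindeberg}
\EE F\big((\phi_{s_m})_m\big)-\EE F\big((\Theta_{0,s_m}\phi_0)_m\big)\longrightarrow0 .
\end{equation}

For a multiple $t$ of $h$, define a hybrid path by $Y^t_m=\phi_{s_m}$ if $s_m\le t$, and $Y_m^t=\Theta_{t,s_m}\phi_t$ otherwise. Let $\mathcal E_t$ be the event that all the maps $\Theta_{s,s'}$ with $t\le s\le s'\le s_{m_*}$ have derivatives up to order $J$ bounded by a constant $K_0$ on the ball of radius $\mathsf R+2$. These events increase with $t$, and $\mathcal E_t$ depends only on the noise after time $t$. Given $\delta>0$, Lemma \ref{flow} provides $K_0$ such that $\PP(\mathcal E_0)\ge1-\delta$ for all $n$.

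We telescope $\EE[F(Y^t)\ind_{\mathcal E_t}]$. The changes of event cost at most $\sum_t\PP(\mathcal E_{t+h}\setminus\mathcal E_t)\le\delta$ in total. For $s_m\le t<s_{m+1}$,
\[
\EE\big[(F(Y^{t+h})-F(Y^t))\ind_{\mathcal E_{t+h}}\big]=\EE U(\phi_{t+h})-\EE U(\Theta_{t,t+h}\phi_t),
\]
where
\[
U(f)=\EE_\xi\Big[F\big(\phi_{s_0},\dots,\phi_{s_m},(\Theta_{t+h,s_l}f)_{l>m}\big)\ind_{\mathcal E_{t+h}}\Big].
\]
There are $O(1/h)$ steps with $t>s_m$, and each costs $\lesssim h^2$ by Lemma \ref{onestep}(ii). There are $O(1/H)$ steps with $t=s_m$, and each costs $\lesssim H^4$ by Lemma \ref{onestep}(i). This proves \eqref{lindeberg}.

We now choose $F$. Let $y_1,y_2,\dots$ be polynomially many linear functionals on $\cC^{m_*+1}$, with bounded norms. Let $\Xi:\RR\to[0,1]$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put
\[
F_0=\Xi\Big(\sum_le^{\Lambda(y_l-1)}\Big).
\]
Its derivatives are $\lesssim1$. It vanishes if some $y_l\ge1$, and for large $n$ it equals $1$ if all $y_l\le\frac12$. We take the functionals
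\[
\pm\frac2{\mathsf R}\,u^{\beta_0/2}e^{u\Delta}Y_m(x),\qquad\pm\frac2\delta\,u^{\beta_0/2}e^{u\Delta}(Y_m-Y_{m'})(x)\quad\text{for }|s_m-s_{m'}|\le\tau .
\]
Here $(u,x)$ runs over a net of polynomial size. The derivatives of $\phi_t$ are bounded by deterministic powers of $n$. So we can choose the net to compute the norms of $\phi_t$ and $\phi_t-\phi_s$ up to an error $1/n$. Then $F_0$ has the vanishing property required for \eqref{lindeberg}.

By Hoeffding's inequality, $\phi_0\to\varphi$ in $\cC$ in probability. By Lemma \ref{flow}, $\Theta_{0,\cdot}\phi_0$ converges in $C([0,T+1];\cC)$ to the solution of the $\Phi^4_d$ equation. For large $\mathsf R$ and small $\tau$, therefore, $F_0=1$ on the continuum path with probability at least $1-\delta$. By \eqref{lindeberg}, with probability at least $1-2\delta$ for large $n$,
\[
\max_m\norm{\phi_{s_m}}_\cC\le\mathsf R,\qquad\max_{|s_m-s_{m'}|\le\tau}\norm{\phi_{s_m}-\phi_{s_{m'}}}_\cC\le\delta .
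\]
Balls of $\cC$ are relatively compact in $H^{-1}$. So the step functions built from $(\phi_{s_m})_m$ are tight in $D([0,T];H^{-1})$, and their limit points are continuous. Apply \eqref{lindeberg} to the product of $F_0$ with a smooth bounded function of finitely many Fourier coefficients at finitely many times, and let $\delta\to0$. This identifies every limit point with the solution of the $\Phi^4_d$ equation.

It remains to compare $\Phi_t$ with $\phi_{s_m}$ for $t\in[s_m,s_{m+1}]$. On $\cA_{m_*}$, Lemma \ref{stay} and \eqref{besov} show that $\norm{\Phi_t-\phi_{s_m}}_{-9/10}=o(1)$ w.o.p., simultaneously for all multiples $t$ of $n^{-11}$. The total jump rate is $O(n^5)$. So, with probability tending to one, there is at most one jump between two consecutive such times. Since $\norm\cdot_{H^{-1}}\le C\norm\cdot_{-9/10}$, the theorem follows. \qed

\appendix

\section{The flow of the regularized equation}

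We use the following results of Jagannath and Perkowski \cite[Section 2, Theorems 2.1 and 3.1]{JP}. Let $d=3$, and rescale the field so that $g=1$. There are functionals $\Upsilon,W,Z_0,Z_1,Z_2$ of the noise such that $\tilde\Phi$ solves \eqref{spde} if and only if $u=e^{3\Upsilon}\tilde\Phi-W$ solves
\begin{equation}\label{jp}
(\partial_t-\Delta+1)u=-6\nabla\Upsilon\cdot\nabla u-e^{-6\Upsilon}u^3+Z_2u^2+Z_1u+Z_0 .
\end{equation}
They converge in probability as $n\to\infty$, uniformly on bounded time intervals: $\Upsilon$ in the H\"older--Besov space $\cC^{1-\epsilon}$, and the others in $\cC^{-1/2-\epsilon}$, for every $\epsilon>0$. Equation \eqref{jp} is globally well posed in $\cC^{3/2-\epsilon}$, with a bound on bounded time intervals in terms of the norms of the coefficients and of the initial condition.

The value of $\chi$ only rescales the stochastic terms from which the coefficients are built, and $\mu$ only changes $Z_0$ and $Z_1$. For $d\le2$, the same reduction holds with $\Upsilon=0$ and $W$ the stationary solution of the linear equation \cite{DD}. In that case $W$ and the $Z_i$ converge in $\cC^{-\epsilon}$. The deterministic results on \eqref{jp} still apply, by viewing functions on $\TT$ as functions of three variables.

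\begin{lemma}\label{flow}
Fix $T$, $\mathsf R$ and $J$. If $f_n\to f$ in $\cC$, then $\Theta_{0,\cdot}f_n$ converges in probability in $C([0,T];\cC)$ to the solution of the $\Phi^4_d$ equation started from $f$. Moreover, the random variables
\[
\sup_{0\le s\le t\le T}\ \sup_{\norm f_\cC\le\mathsf R}\ \max_{j\le J}\ \norm{D^j\Theta_{s,t}(f)}
\]
form a tight sequence, the derivatives being those of maps from $\cC$ to $\cC$.
\end{lemma}

\begin{proof}
The change of variables $\tilde\Phi\mapsto u$ is an affine isomorphism of $\cC$, and both it and its inverse converge. So it is enough to study \eqref{jp} with coefficients in a bounded set. Measure time from $s$, and use the norm
\[
\sup_{t\le t_0}\Big\{\norm{u_t}_\cC+t^{(5/4+\beta_0)/2}\norm{u_t}_{\cC^{5/4}}\Big\}.
\]
On a ball for this norm, interpolation gives $\norm{u_t}_\infty\le Ct^{-\beta_0/2}$ and $\norm{u_t}_{\cC^\beta}\le Ct^{-(\beta+\beta_0)/2}$ for $0<\beta\le\frac54$. Since $\beta_0\le0.51$, the product estimate bounds the right side of \eqref{jp} by $Ct^{-4/5}$ in $\cC^{-1/2-\epsilon}$, for small $\epsilon$. By the smoothing bounds for the heat semigroup, the Duhamel integral gains a positive power of $t_0$ in the norm above.

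The mild form of \eqref{jp} is thus a fixed point problem for a cubic polynomial map, which is a contraction when $t_0$ is small in terms of the norms of the data. Its solution depends continuously on the coefficients. By the implicit function theorem it depends smoothly on the initial condition, with bounded derivatives of each order. At time $t_0$ the solution is bounded in $\cC^{3/2-2\epsilon}$, and from then on the global bound applies. Hence all solutions stay in a fixed ball of $\cC$ up to time $T$. The flow is a composition of a bounded number of local solution maps, and both claims follow.
\end{proof}

\end{document}
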